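# Superrigidity of Bernoulli shifts in negative curvature, and a counterexample to Popa's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowen proved that all Bernoulli shifts of nonabelian free groups of finite rank are stably orbit equivalent. We show that, in contrast, Bernoulli shifts are cocycle superrigid for countable targets when the group is a rank one lattice outside $\mathrm{PSL}_2(\mathbb R)$, or a hyperbolic group whose boundary is connected and has no cut pair. This settles the orbit equivalence superrigidity problem for Bernoulli shifts of lattices in simple Lie groups. It also gives W\*-superrigid Bernoulli shifts of groups with positive first $\ell^2$-Betti number. Popa conjectured that vanishing of this Betti number implies cocycle superrigidity. We prove this for torsion-free hyperbolic groups and countable targets, and disprove it in general with a circle-valued cocycle.

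## 1. Introduction

A *Bernoulli shift* of a countable group $\Gamma$ is the shift action on $X=(K,\kappa)^\Gamma$, where $(K,\kappa)$ is a standard probability space and $\kappa$ is not a point mass. A *cocycle* is a measurable map $c:\Gamma\times X\to\Lambda$ with $c(gh,x)=c(g,hx)c(h,x)$. Two cocycles are *cohomologous* if $c(g,x)=\varphi(gx)c'(g,x)\varphi(x)^{-1}$ for some measurable $\varphi$. We call a free ergodic probability measure preserving (p.m.p.) action

- *discretely superrigid* if every cocycle into a countable group is cohomologous to a homomorphism;
- *$\mathcal U_{\rm fin}$-superrigid* if the same holds for all targets in Popa's class $\mathcal U_{\rm fin}$, which contains the countable groups and the compact metrizable groups;
- *OE-superrigid* if every free ergodic p.m.p. action of a countable group that is stably orbit equivalent to it is induced from a conjugate of it (in particular, orbit equivalence implies conjugacy);
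- *W\*-superrigid* if every free ergodic p.m.p. action with an isomorphic crossed product is conjugate to it.

### Previous results

Bowen [B2, B3] showed that stable orbit equivalence remembers neither the base entropy of a Bernoulli shift of $\mathbb F_r$ nor the rank, for $1<r<\infty$. At the other extreme, Popa [P1, P2] proved $\mathcal U_{\rm fin}$-superrigidity for Bernoulli shifts of infinite Kazhdan groups and of nonamenable products of two infinite groups. Ioana [Io] proved W\*-superrigidity for ICC Kazhdan groups. Cocycle superrigidity was extended to groups with $L^2$-rigid von Neumann algebra [PS], to nonamenable inner amenable groups [TD], and to groups measure equivalent to these [BT].

Peterson and Sinclair [PS] showed that $\mathcal U_{\rm fin}$-superrigidity of the Bernoulli shifts of $\Gamma$ forces $\beta_1^{(2)}(\Gamma)=0$. The converse has been the expected dividing line (see [PS] and the introduction of [BT]).

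**Popa's conjecture.** *If $\Gamma$ is nonamenable and $\beta_1^{(2)}(\Gamma)=0$, its Bernoulli shifts are $\mathcal U_{\rm fin}$-superrigid.*

To my knowledge, OE-superrigidity of Bernoulli shifts was not known for any lattice in $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, nor for any group with $\beta_1^{(2)}>0$.

### New results

**Theorem A.** *Every Bernoulli shift of $\Gamma$ is discretely superrigid in each of the following cases.*

*(a) $\Gamma$ is a nonelementary hyperbolic group, and $\partial\Gamma\setminus F$ is connected whenever $|F|\le2$.*

*(b) $\Gamma$ is a lattice in a connected centre-free simple Lie group of real rank one other than $\mathrm{PSL}_2(\mathbb R)$.*

*(c) $\Gamma$ is a torsion-free nonelementary hyperbolic group with $\beta_1^{(2)}(\Gamma)=0$.*

Case (a) includes the fundamental groups of all closed negatively curved manifolds of dimension at least 3. More generally, it includes every one-ended hyperbolic group that is not virtually a surface group and does not split over a two-ended subgroup [Bd, Sw].

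**Corollary B.**

1. *If $\Gamma$ is as in Theorem A and has no nontrivial finite normal subgroup, its Bernoulli shifts are OE-superrigid and W\*-superrigid. If $\Gamma$ is also sofic, two of them are stably orbit equivalent if and only if their bases have equal entropy.*
2. *Let $\Gamma$ be a lattice in a connected noncompact centre-free simple Lie group $G$. Its Bernoulli shifts are OE-superrigid if and only if $G\not\cong\mathrm{PSL}_2(\mathbb R)$.*
3. *There are groups with $\beta_1^{(2)}>0$ that satisfy all conclusions of part 1. The fundamental group of any compact hyperbolic 3-manifold with nonempty totally geodesic boundary is an example.*

**Theorem C.** *There is a finitely generated nonamenable group $\Gamma$ with $\beta_1^{(2)}(\Gamma)=0$ such that every Bernoulli shift of $\Gamma$ has an $\mathbb R/\mathbb Z$-valued cocycle that is not cohomologous to a homomorphism.*

So Popa's conjecture is false. By [PS], the von Neumann algebra of this group is not $L^2$-rigid. I do not decide whether the conjecture holds for all groups when the targets are countable, or for all targets when the group is finitely presented.

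### Method and credit

Theorem A comes from an inequality for random partitions that are factors of i.i.d. (Theorem D): if neighbours are rarely separated, then any two points are rarely separated. The boundary of such a partition is sparse, and in the sparse limit it accumulates at no more than two points at infinity. Two points do not separate the boundary at infinity, and this allows a random walk smoothing to halve the density of the partition's boundary. We then iterate.

The thinness of sparse factors of i.i.d. is a known principle. It goes back to Chifan–Ioana [CI] and was developed by Frączyk [Fr] and Csóka–Mester–Pete [CMP]. Lemma 1 is a version of it, proved with a random ordering as in [CHV]. Lemma 2 is a variant of the "magic lemma" of Benjamini–Schramm [BS], used in hyperbolic graphs by Hutchcroft [Hu]. The passage from Theorem D to cocycles follows Popa's deformation argument [P1, Fu]. Section 6 is independent of the rest. It uses long words with free prefixes to obtain small corrections, a device also used in the isomorphism of the free group factors [OA].

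We use two standard facts about Bernoulli shifts: they are mixing, and $L^2_0(X)$ embeds in a multiple of the regular representation.

## 2. Sparse factors of i.i.d.

A *factor subset* $W\subset\Gamma$ is an equivariant measurable function of a Bernoulli shift, where $\Gamma$ acts on its subsets by left translation. Its *density* is $\mathbb P(e\in W)$. The next lemma transfers counting inequalities from finite sets to sparse factor subsets.

**Lemma 1.** *Let $\mathcal B$ be a finite family of nonempty finite subsets of $\Gamma$. Suppose that every finite $\Phi\subset\Gamma$ satisfies*
$$\#\{g\in\Gamma: gY\subset\Phi\text{ for some }Y\in\mathcal B\}\le\eta|\Phi|.$$
*Then every factor subset $W$ of density $\delta\in(0,1)$ satisfies*
$$\mathbb P(Y\subset W\text{ for some }Y\in\mathcal B)\le\delta\Big(4\eta+\frac{2\sum_{Y\in\mathcal B}|Y|}{\log(1/\delta)}\Big).$$

*Proof.* We may assume that $W$ is a function of independent uniform signs $x_i$, indexed by $I=\Gamma\times\mathbb N$. By approximation, we may also assume that $\{e\in W\}$ is a *cylinder event*, meaning that it depends on finitely many signs.

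Order $I$ by an independent family of i.i.d. uniform labels. For a cylinder event $A$ of positive probability and a given order $\prec$, define on $A$
$$m_i^A=\mathbb E\,[x_i\mid A,\ (x_j)_{j\prec i}].$$
This vanishes unless $A$ depends on $x_i$.

Let $D(a\|b)$ be the relative entropy between the laws on $\{\pm1\}$ with means $a$ and $b$. For cylinder events $A'\subset A$, the chain rule for relative entropy gives, for each order,
$$\log\frac{\mathbb P(A)}{\mathbb P(A')}=\mathbb E\Big[\sum_iD(m_i^{A'}\|m_i^A)\Bigm|A'\Big].$$
Since $D(a\|b)\ge(a-b)^2/2$ and $D(a\|0)\le a^2$, we obtain
$$\mathbb E\Big[1_{A'}\sum_i(m_i^{A'}-m_i^A)^2\Big]\le2\,\mathbb P(A')\log\frac{\mathbb P(A)}{\mathbb P(A')},\tag{1}$$
$$\mathbb P(A)\log\frac1{\mathbb P(A)}\le\mathbb E\Big[1_A\sum_i(m_i^A)^2\Big]\le2\,\mathbb P(A)\log\frac1{\mathbb P(A)}.\tag{2}$$

Write $m_i^g=m_i^{\{g\in W\}}$, and set
$$p_i(g)=1_{\{g\in W\}}(m_i^g)^2,\qquad q_i(g)=\max_{Y\in\mathcal B}\min_{y\in Y}p_i(gy).$$
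Each $p_i$ has finite support. Apply the hypothesis to the sets $\{p_i>t\}$ and integrate over $t>0$. This gives $\sum_gq_i(g)\le\eta\sum_gp_i(g)$. Now sum over $i\in\{e\}\times\mathbb N$ and take expectations. The expectations of $p_i(g)$ and $q_i(g)$ are unchanged when $i$ and $g$ are translated together, so by (2),
$$\mathbb E\sum_{i\in I}q_i(e)\le\eta\,\mathbb E\sum_{i\in I}p_i(e)\le2\eta\delta\log(1/\delta).\tag{3}$$

Partition the event in the statement into cylinder events $A_Y\subset\{Y\subset W\}$, and discard the empty ones. Put $\alpha_Y=\mathbb P(A_Y)\le\delta$. On $A_Y$, choosing $y\in Y$ to minimize $p_i(y)$ shows that
$$(m_i^{A_Y})^2\le2q_i(e)+2\sum_{y\in Y}(m_i^{A_Y}-m_i^y)^2.$$
By (1) and (2),
$$\alpha_Y\log(1/\delta)\le2\,\mathbb E\Big[1_{A_Y}\sum_iq_i(e)\Big]+4|Y|\,\alpha_Y\log(\delta/\alpha_Y).$$
The last term is at most $2|Y|\delta$. Sum over $Y$ and use (3). ∎

## 3. Sparse sets in hyperbolic spaces

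Write $(y|y')_g$ for the Gromov product based at $g$. A *$(D,M)$-tripod at $g$* is a union of three finite sets $Y_1,Y_2,Y_3$, each with at least $M$ points, such that $(y|y')_g\le D$ whenever $y\in Y_i$, $y'\in Y_j$ and $i\ne j$.

**Lemma 2.** *Fix a connected hyperbolic graph of bounded degree and an integer $D\ge0$. There is a constant $C$ such that, for all sufficiently large $M$, every finite vertex set $\Phi$ contains $(D,M)$-tripods at no more than $C|\Phi|/M$ vertices.*

*Proof.* Choose a root $o$ and put $|y|=d(o,y)$. Give each vertex $y\ne o$ a parent, which is a neighbour closer to $o$. For $t\le|y|$, let $y(t)$ be the ancestor of $y$ at level $t$. By hyperbolicity there is an integer $\theta\ge1$ such that $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\theta$ for all vertices, and
$$2\big(t-(y|y')_o\big)_+\le d\big(y(t),y'(t)\big)\le2\big(t-(y|y')_o\big)_++\theta\tag{4}$$
for all $t\le\min(|y|,|y'|)$.

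Put $\ell=D+\theta$ and $r=3\ell+\theta$. Let $b$ bound the cardinality of balls of radius $2r+\theta+1$. Assume $M\ge2b$ and put $m=M/(2b)$.

Call a vertex *heavy* if at least $m$ of its descendants, itself included, lie in $\Phi$. The heavy vertices form a finite rooted tree with at most $|\Phi|/m$ leaves. This tree therefore has at most $|\Phi|/m$ *branch vertices*, that is, vertices with at least two heavy children. A *split pair* is a pair of heavy vertices $z_1,z_2$ on the same level with $\theta<d(z_1,z_2)\le2r$.

*Step 1: if $\Phi$ contains a tripod at $g$, the ball $B(g,r)$ contains a split pair.* At most one of the sets $Y_i$ contains a point with $(y|o)_g>\ell$. So we may assume that all $y\in Y_1\cup Y_2$ satisfy
$$(y|g)_o=|g|-(y|o)_g\ge|g|-\ell.$$
Put $t=|g|+\ell$. If such a $y$ has $|y|<t$, then $d(y,g)\le3\ell$. If $|y|\ge t$, then (4) gives $d(y(|g|),g)\le2\ell+\theta$, and so $y(t)\in B(g,r)$.

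Hence, for $i=1,2$, some $z_i\in B(g,r)$ on level $t$ has at least $(M-b)/b\ge m$ descendants in $Y_i$. Descendants $y_1\in Y_1$ and $y_2\in Y_2$ satisfy $(y_1|y_2)_o\le|g|+D$. By (4), $d(z_1,z_2)\ge2(\ell-D)>\theta$.

*Step 2: there are at most $rb^2|\Phi|/m$ split pairs.* Let $(z_1,z_2)$ be a split pair on level $t$. The last common ancestor of $z_1$ and $z_2$ is a branch vertex. Let $t'-1<t$ be the last level before $t$ on which either has an ancestor that is a branch vertex. By (4), $d(z_1(t'),z_2(t'))\le2r+\theta$. Both vertices thus lie within $2r+\theta+1$ of one branch vertex, so there are at most $b^2|\Phi|/m$ possibilities for $(z_1(t'),z_2(t'))$.

Given this pair, follow the heavy tree away from the root from each member, up to the first branch vertex or leaf. Call the endpoints $y$ and $y'$. Then $z_1=y(t)$ and $z_2=y'(t)$, and (4) forces $(y|y')_o<t\le(y|y')_o+r$. This leaves at most $r$ choices of $t$.

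Each split pair accounts for at most $b$ vertices $g$ in Step 1, so we may take $C=2rb^4$. ∎

Let $\Gamma$ have a finite symmetric generating set $S$. Its Cayley graph has edges $\{g,gs\}$ for $s\in S$.

**Definition.** Suppose $\Gamma$ acts properly, isometrically and nonelementarily on a proper geodesic hyperbolic space $\mathbb X$ that is quasi-isometric to a bounded degree graph. Fix $o\in\mathbb X$, and let $\mathcal L\subset\partial\mathbb X$ be the limit set. We call $\Gamma$ *admissible* if it has such an action satisfying the following two conditions.

- **(G1)** $\mathcal L\setminus F$ is connected whenever $|F|\le2$.
- **(G2)** For each $\xi\in\mathcal L$ and each neighbourhood $V$ of $\xi$ in $\mathbb X\cup\partial\mathbb X$, there is a neighbourhood $U$ of $\xi$ such that any $g,h$ with $go,ho\in U$ are joined by a path in the Cayley graph whose vertices $v$ all satisfy $vo\in V$.

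Admissible groups contain $\mathbb F_2$, so they are nonamenable.

**Lemma 3.** *The groups in Theorem A(a) and A(b) are admissible.*

*Proof.* A point $v$ on a geodesic $[p,q]$ satisfies $(v|p)_o\ge(p|q)_o$. So geodesics between points near $\xi$ stay near $\xi$. This proves case (a), with $\mathbb X$ the Cayley graph.

In case (b), let $\mathbb X$ be the symmetric space, of dimension $d\ge3$. Then $\mathcal L=S^{d-1}$, which gives (G1). By [GR], $\Gamma$ acts cocompactly on the complement $\mathbb X_0$ of an invariant, locally finite, possibly empty family of open horoballs with disjoint closures. Take $o\in\mathbb X_0$. Paths in $\mathbb X_0$ are followed at bounded distance by images of Cayley paths. It therefore suffices to join any two points of $\mathbb X_0$ sufficiently near $\xi$ by a path in $\mathbb X_0\cap V$.

Metrize the compactification, and suppose $V$ contains the $2\varepsilon$-ball about $\xi$. Only finitely many of the horoballs have diameter at least $\varepsilon$. Choose a neighbourhood $V'$ of $\xi$, inside the $\varepsilon$-ball, that misses all of these except possibly one centred at $\xi$. The horosphere $\Sigma$ bounding that one is homeomorphic to $\mathbb R^{d-1}$, and $d-1\ge2$. So $\Sigma\setminus V$ lies in a compact subset of $\Sigma$ with connected complement in $\Sigma$. Shrink $V'$ to miss this compact set.

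Now any two points of $V'$ on the same boundary horosphere are joined within that horosphere and within $V$. Given points of $\mathbb X_0$ sufficiently near $\xi$, the geodesic between them lies in $V'$. Replace each of its excursions into a horoball by such a path. ∎

**Lemma 4.** *Let $\Gamma$ be admissible, and let $W_k$ be factor subsets with positive densities tending to $0$. Suppose the laws of $W_k$ conditioned on $e\in W_k$ converge weakly to the law of a random set $W$. Then almost surely $Wo$ has at most two accumulation points in $\partial\mathbb X$.*

*Proof.* Define tripods in $\Gamma$ using the left-invariant pseudometric $d(go,ho)$. The orbit map, followed by a quasi-isometry to a bounded degree graph, has fibres of bounded size. By the Morse lemma it sends bounded Gromov products to bounded Gromov products. Hence Lemma 2 also holds for tripods in $\Gamma$, with some constant $C(D)$.

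Apply Lemma 1 to the family of $(D,M)$-tripods at $e$ contained in a fixed finite set $B\subset\Gamma$. Divide by the density of $W_k$, let $k\to\infty$, and then let $B$ increase to $\Gamma$. For large $M$ we get
$$\mathbb P\big(W\text{ contains a }(D,M)\text{-tripod at }e\big)\le4C(D)/M.$$
A set with three accumulation points contains, for some integer $D$, a $(D,M)$-tripod at $e$ for every $M$. This event therefore has probability zero. ∎

## 4. The partition inequality

A *factor partition* is an equivalence relation $\sim$ on $\Gamma$ that is an equivariant measurable function of a point $\omega$ in a Bernoulli shift. Its boundary is the factor subset
$$W=\{g:\ g\not\sim gs\text{ for some }s\in S\}.$$
Write $\delta(\sim)=\mathbb P(e\in W)$, and write $[g]$ for the class of $g$.

**Theorem D.** *If $\Gamma$ is admissible, there is a constant $C$ such that every factor partition satisfies*
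$$\sup_{g\in\Gamma}\mathbb P(e\not\sim g)\le C\,\delta(\sim).$$

Let $\nu$ be the average of the point mass at $e$ and the uniform measure on $S$. Let $Z_n$ be the random walk from $e$ with step law $\nu$, independent of the partition, and put
$$a_n(\sim)=\mathbb P(e\not\sim Z_n).$$
A walk that changes class must visit $W$, so $a_n\le n\delta$. The geometry improves this bound by an arbitrarily large factor.

**Lemma 5.** *For every $\varepsilon>0$ there is $N$ such that every factor partition with $\delta\le N^{-2}$ satisfies $a_n\le\varepsilon n\delta$ for some $1\le n\le N$.*

*Proof.* Otherwise there are factor partitions $\sim_k$ with $0<\delta_k\le k^{-2}$ and $a_n(\sim_k)>\varepsilon n\delta_k$ for all $n\le k$. Condition $\sim_k$ on $e\in W_k$, and pass to a subsequence along which these laws converge in the compact space of equivalence relations on $\Gamma$. Let $\approx$ be a random relation with the limit law, and let $W$ be its boundary. By Lemma 4, the set $F\subset\partial\mathbb X$ of accumulation points of $Wo$ has at most two elements.

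Each $\xi\in\mathcal L\setminus F$ has a neighbourhood that misses $Wo$. A Cayley path that misses $W$ stays in one class. So by (G2), all $g$ with $go$ sufficiently near $\xi$ lie in one class. This class is a locally constant function of $\xi\in\mathcal L\setminus F$, and hence is constant by (G1).

The walk $Z_no$ converges almost surely to a point of $\mathcal L$ whose law has no atoms [MT, Theorem 1.1]. Let $Z,Z'$ be independent walks, independent of $\approx$. Almost surely their limits avoid $F$, so both walks eventually stay in the same class. Thus
$$q(j,l):=\mathbb P(Z_j\not\approx Z'_l)\longrightarrow0\quad\text{as }\min(j,l)\to\infty.\tag{5}$$

On the other hand, translating by $Z_j^{-1}$ and using the symmetry of $\nu$ gives
$$a_n(\sim_k)\le\sum_{j=0}^{n-1}\mathbb P(Z_j\in W_k,\ e\not\sim_kZ_n)=\delta_k\sum_{j=0}^{n-1}\mathbb P(Z_j\not\sim_kZ'_{n-j}\mid e\in W_k).$$
Letting $k\to\infty$, we get $\varepsilon\le\frac1n\sum_{j<n}q(j,n-j)$ for every $n$. This contradicts (5). ∎

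The next lemma uses only nonamenability.

**Lemma 6.** *There is a constant $C_0=C_0(\Gamma,S)$ with the following property. For every $n\ge1$ and every factor partition $\sim$ with $\delta\le n^{-2}$, there is a factor partition $\sim'$ such that*
$$\delta(\sim')\le C_0\,a_n/n,\qquad\mathbb P(e\not\sim g)\le\mathbb P(e\not\sim'g)+4n\delta\quad\text{for all }g\in\Gamma.$$

*Proof.* Translation defines an orthogonal representation $\pi$ of $\Gamma$ on $\int^\oplus\ell^2(\Gamma/{\sim_\omega})\,d\omega$. Let $\zeta(\omega)$ be the basis vector of the class $[e]$. Then $\pi(g)\zeta$ is the basis vector of $[g]$. The operator $Q=\sum_g\nu(g)\pi(g)$ satisfies $0\le Q\le1$, and $a_n=\langle(1-Q^n)\zeta,\zeta\rangle$.

Set $F_g=\pi(g)Q^n\zeta$. Thus $F_g(\omega)$ is the law of the class $[gZ_n]$, given $\omega$. Since $(1-t)t^{2n}\le(1-t^n)/n$ on $[0,1]$,
$$\mathcal E:=\sum_{s\in S}\mathbb E\|F_s-F_e\|_2^2=4|S|\,\langle(1-Q)Q^{2n}\zeta,\zeta\rangle\le4|S|\,a_n/n.$$

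Let $u_g=1-\|F_g\|_\infty$. This is an equivariant real-valued function of the Bernoulli shift, and $|u_s-u_e|\le\|F_s-F_e\|_2$. The spectral gap of the regular representation gives $\operatorname{Var}(u_e)\le C_1\mathcal E$, with $C_1=C_1(\Gamma,S)$. Also $\mathbb Eu_e\le a_n\le n\delta$, so $(\mathbb Eu_e)^2\le n\delta a_n\le a_n/n$. Therefore
$$\mathbb Eu_e^2\le(4|S|C_1+1)\,a_n/n.$$

If $u_g<1/4$, let $\chi(g)$ be the unique class of $F_g$-mass greater than $3/4$. Otherwise let $\chi(g)=[g]$. Declare $g\sim'h$ when $\chi(g)=\chi(h)$. If $e\not\sim's$, then $u_e\ge1/4$, or $u_s\ge1/4$, or $\|F_s-F_e\|_2\ge1/2$. By Markov's inequality,
$$\delta(\sim')\le16(|S|+1)\,\mathbb Eu_e^2+4\mathcal E\le C_0\,a_n/n.$$

Finally, $\chi(g)\ne[g]$ implies $1-F_g([g])>3/4$. This has probability at most $\frac43a_n\le2n\delta$. Applying this bound at $e$ and at $g$ gives the second inequality. ∎

*Proof of Theorem D.* Take $N$ from Lemma 5 with $\varepsilon=1/(2C_0)$, and suppose first that $\delta=\delta(\sim)\le N^{-2}$. Applying Lemmas 5 and 6 repeatedly gives factor partitions $\sim_k$, starting from $\sim$, with $\delta(\sim_k)\le2^{-k}\delta$ and
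$$\mathbb P(e\not\sim_kg)\le\mathbb P(e\not\sim_{k+1}g)+4N2^{-k}\delta.$$
For fixed $g$ of word length $|g|$, we have $\mathbb P(e\not\sim_kg)\le|g|2^{-k}\delta\to0$. Summing gives $\mathbb P(e\not\sim g)\le8N\delta$. If instead $\delta>N^{-2}$, the inequality holds trivially with $C=N^2$. ∎

## 5. Superrigidity

### Proof of Theorem A(a) and A(b)

We prove the conclusion for every admissible group. Let $c:\Gamma\times K^\Gamma\to\Lambda$ be a cocycle with $\Lambda$ countable. Let $\Omega=(K\times K\times[0,1])^\Gamma$ with the product measure, and write its points as $\omega=(x,y,\tau)$.

For $t\in[0,1]$, define $z_t(\omega)\in K^\Gamma$ to have coordinate $y_g$ if $\tau_g<t$, and $x_g$ otherwise. Each $z_t$ is equivariant and measure preserving, so $c_t(g,\omega)=c(g,z_t(\omega))$ is a cocycle. Approximating $c(s,\cdot)$ by functions of finitely many coordinates shows that
$$\sum_{s\in S}\mathbb P\big(c_t(s,\cdot)\ne c_{t'}(s,\cdot)\big)\to0\quad\text{uniformly as }|t-t'|\to0.\tag{6}$$

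Partition $\Gamma$ into the level sets of $g\mapsto c_{t'}(g^{-1},\omega)^{-1}c_t(g^{-1},\omega)$. By the cocycle identity,
$$g\sim h\iff c_t(h^{-1}g,g^{-1}\omega)=c_{t'}(h^{-1}g,g^{-1}\omega).$$
So this is a factor partition, and $\delta(\sim)$ is at most the sum in (6). By Theorem D, whenever $|t-t'|$ is sufficiently small,
$$\mathbb P\big(c_t(g,\cdot)=c_{t'}(g,\cdot)\big)\ge3/4\quad\text{for all }g\in\Gamma.\tag{7}$$

A standard convexity argument now shows that $c_t$ and $c_{t'}$ are cohomologous. Let $\Gamma$ act on $\Omega\times\Lambda$ by
$$g(\omega,\lambda)=\big(g\omega,\ c_t(g,\omega)\,\lambda\,c_{t'}(g,\omega)^{-1}\big).$$
Let $f\in L^2(\Omega\times\Lambda)$ be the element of least norm in the closed convex hull of the orbit of $1_{\Omega\times\{e\}}$. It is invariant and nonnegative, and $\sum_\lambda f(\omega,\lambda)\le1$. By (7), $\mathbb Ef(\omega,e)\ge3/4$. The set of $\omega$ for which some $\lambda$ has $f(\omega,\lambda)>1/2$ is therefore invariant and of positive measure, hence conull. This $\lambda=\varphi(\omega)$ is unique, and invariance gives $c_t(g,\omega)=\varphi(g\omega)c_{t'}(g,\omega)\varphi(\omega)^{-1}$.

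After finitely many such steps, $c_0=c(\cdot,x)$ and $c_1=c(\cdot,y)$ are cohomologous over $\Omega$. We finish with the Popa–Furman untwisting lemma, in the form of [BT, Lemma 1.1]:

> Let $w_0,w_1$ be cocycles into a countable group over p.m.p. actions $X_0,X_1$, with $X_1$ weakly mixing. If their lifts to $X_0\times X_1$ are cohomologous, then both are cohomologous to a homomorphism.

Apply it with $X_0=K^\Gamma$ and $X_1=(K\times[0,1])^\Gamma$. ∎

### Proof of Theorem A(c)

We use strong accessibility ([LT, Corollary 2.7]; see also the proof of [CM, Corollary 1.2]). Start with a torsion-free hyperbolic group and repeatedly pass to the vertex groups of Grushko and cyclic JSJ decompositions. All groups obtained are hyperbolic. After finitely many steps, each is trivial, cyclic, a closed surface group, or one-ended with no cyclic splitting. We induct on the depth of this hierarchy.

Since $\beta_1^{(2)}(\Gamma)=0$, the group $\Gamma$ is neither a nontrivial free product nor a surface group. If it has no cyclic splitting, case (a) applies by [Bd, Sw].

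Otherwise $\Gamma$ is the fundamental group of a finite graph of groups with infinite cyclic edge groups and vertex groups $G_v$ of smaller depth. All $\ell^2$-Betti numbers of $\mathbb Z$ vanish, so Mayer–Vietoris gives $\sum_v\beta_1^{(2)}(G_v)=\beta_1^{(2)}(\Gamma)=0$. By induction, the Bernoulli shifts of every noncyclic $G_v$ are discretely superrigid. Some $G_v$ is noncyclic, since otherwise $\Gamma$ would commensurate an infinite cyclic subgroup and be elementary.

Let $c$ be a cocycle into a countable group $\Lambda$ over a Bernoulli shift $X$ of $\Gamma$. The restriction of $X$ to a subgroup is again a Bernoulli shift. After replacing $c$ by a cohomologous cocycle, we may therefore assume that the subgroup
$$N=\{g:\ c(g,\cdot)\text{ is essentially constant}\}$$
contains some $G_v$.

Suppose $J\le\Gamma$ is infinite and $\varphi:X\to\Lambda$ satisfies $\varphi(jx)=\rho_1(j)\varphi(x)\rho_2(j)^{-1}$ for homomorphisms $\rho_1,\rho_2:J\to\Lambda$. The set $\{(x,x'):\varphi(x)=\varphi(x')\}$ is $J$-invariant and has positive measure. By mixing it is conull, so $\varphi$ is constant. This gives two rules, both due to Popa [P1].

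- If $N\cap g^{-1}Ng$ is infinite, then $g\in N$. Take $\varphi=c(g,\cdot)$.
- If $c|_G$ is cohomologous to a homomorphism and $G\cap N$ is infinite, then $G\subset N$. Take for $\varphi$ the function that untwists $c|_G$.

If a vertex stabilizer of the Bass–Serre tree lies in $N$, then so does the stabilizer of each adjacent vertex. This follows from the first rule if that stabilizer is cyclic, and from the second if it is not. So $N$ contains every vertex stabilizer, and the first rule gives $N=\Gamma$. ∎

### Proof of Corollary B

*Part 1.* A free, weakly mixing, discretely superrigid action of a group with no nontrivial finite normal subgroup is OE-superrigid ([P1, §5]; see also [Fu, Theorem 1.8]). For nonelementary hyperbolic groups and rank one lattices, every free ergodic p.m.p. crossed product has a unique Cartan subalgebra up to unitary conjugacy [PV]. An isomorphism of crossed products thus yields an orbit equivalence, which gives W\*-superrigidity.

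A Bernoulli shift is not induced from a proper subgroup. So stably orbit equivalent Bernoulli shifts of $\Gamma$ are conjugate. For sofic groups containing $\mathbb Z$, conjugacy is equivalent to equality of base entropies [B1, St].

*Part 2.* By Borel density, $\Gamma$ has no nontrivial finite normal subgroup. In higher rank $\Gamma$ has property (T) and [P1] applies. In rank one, part 1 applies unless $G=\mathrm{PSL}_2(\mathbb R)$.

In that case the orbit relation is treeable [CGMT], of finite cost greater than 1. By [Hj], the action is stably orbit equivalent to a free action of some $\mathbb F_r$. Replace one generator by a free $\mathbb Z^2$-action with the same orbits. This gives a free action of $\mathbb Z^2*\mathbb F_{r-1}$ with the same orbit relation. That group has no finite index subgroup isomorphic to $\Gamma$, because $\Gamma$ does not contain $\mathbb Z^2$.

*Part 3.* For such a manifold $M$, the group $\pi_1M$ is torsion-free, linear and hyperbolic. Its boundary is a Sierpiński carpet, so it falls under Theorem A(a). Since $M$ is aspherical and homotopy equivalent to a 2-complex, $\beta_1^{(2)}(\pi_1M)\ge-\chi(M)=-\chi(\partial M)/2>0$. ∎

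## 6. The counterexample

We impose infinitely many relations on a free product $H*\langle a\rangle$. The $k$th relation removes von Neumann dimension $2^{-k}$ from a one-dimensional space of $\ell^2$-cocycles, so none survive. For a circle-valued cocycle, however, the error in a relation is bounded regardless of its length. A long relation can then be repaired by a very small perturbation.

### The group

For $k\ge1$ put $m_k=2^k$ and $L_k=100^k$. Let $\Pi$ be the free product of cyclic groups $\langle s_k\rangle$ of order $m_k$ and infinite cyclic groups $\langle h_{k,i}\rangle$, for $k\ge1$ and $1\le i\le L_k$. By the Higman–Neumann–Neumann theorem, $\Pi$ embeds in a two-generator group $H_0$. Put $H=H_0\times H_0$, with $\Pi$ inside the first factor.

In $H*\langle a\rangle$, with products taken in increasing order, define
$$r_k=\Big(\prod_{i=1}^{L_k}h_{k,i}\,a\,h_{k,i}^{-1}\Big)s_k,\qquad g_{k,i}=\Big(\prod_{j<i}h_{k,j}\,a\,h_{k,j}^{-1}\Big)h_{k,i}.$$
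Set
$$\Gamma=\big(H*\langle a\rangle\big)\big/\langle\!\langle\,r_k^{m_k}:k\ge1\,\rangle\!\rangle.$$

Sending $a$ to $e$ defines a retraction $\Gamma\to H$. So $\Gamma$ contains $H$, is nonamenable, and is generated by five elements. The retraction sends $r_k$ to $s_k$ and $g_{k,i}$ to $h_{k,i}$. Hence $s_k\mapsto r_k$, $h_{k,i}\mapsto g_{k,i}$ defines an isomorphism of $\Pi$ onto a subgroup $\Pi'\le\Gamma$.

Let $E$ be a $\Gamma$-module. A *crossed homomorphism* is a map $b$ into $E$ with $b(gh)=b(g)+g\,b(h)$. Each $u\in E$ determines a unique crossed homomorphism on $H*\langle a\rangle$ with $b|_H=0$ and $b(a)=u$. It satisfies $b(r_k)=\sum_ig_{k,i}u$. It therefore descends to $\Gamma$ if and only if
$$D_ku=0\ \text{ for all }k,\qquad\text{where }\ D_k=\Big(\sum_{j=0}^{m_k-1}r_k^j\Big)\Big(\sum_{i=1}^{L_k}g_{k,i}\Big)\in\mathbb Z\Gamma.\tag{8}$$

In an orthogonal or unitary representation $V$ of $\Gamma$, let $p_k=m_k^{-1}\sum_jr_k^j$ be the projection onto the $r_k$-invariant vectors, and put
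$$A_k=\frac{D_k}{m_k\sqrt{L_k}}=\frac1{\sqrt{L_k}}\,p_k\sum_ig_{k,i}.$$

**Lemma 7.** *If $V$ embeds in a multiple of the regular representation of $\Gamma$, then*
$$A^{(n)}=(A_1,\dots,A_n):V\to\bigoplus_{k\le n}p_kV$$
*has a right inverse of norm at most $2^{n+1}$.*

*Proof.* Put $\gamma=2^{-n-1}$. It suffices to prove that
$$\Big\|\sum_{k\le n}A_k^*\xi_k\Big\|^2\ge\gamma^2\sum_{k\le n}\|\xi_k\|^2\quad\text{for all }\xi_k\in p_kV.\tag{9}$$
This inequality involves only $\Pi'$, and it passes to direct sums and subrepresentations. So we may take $V=\ell^2(\Pi';\mathbb R)$.

Form a bipartite graph as follows. On one side are the *points* $v\in\Pi'$. On the other are the *cells*, which are the cosets $\langle r_k\rangle w$ with $k\le n$ and $w\in\Pi'$. Join $v$ to $\langle r_k\rangle g_{k,i}v$ for each $k\le n$ and $i\le L_k$.

This graph is a forest. Indeed, a nonbacktracking passage through a cell multiplies a point on the left by $g_{k,i'}^{-1}r_k^jg_{k,i}$, where $0\le j<m_k$ and $(i',j)\ne(i,0)$. The next passage starts with an index different from $(k,i')$. Successive factors therefore form a nonempty reduced word in the free product $\Pi'$.

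A cell $c$ of type $k$ has degree $m_kL_k$. Put $q_c=1/(m_kL_k)$. Each point $v$ then satisfies
$$\sum_{c\text{ adjacent to }v}q_c=\sum_{k\le n}2^{-k}=1-2\gamma.$$
The function $\xi_k$ is constant on each cell $c$ of type $k$. Let $\phi(c)$ be $\sqrt{m_k}$ times its value there. Then $\|\phi\|^2=\sum_k\|\xi_k\|^2$, and $\Psi=\sum_kA_k^*\xi_k$ is given by
$$\Psi(v)=\sum_{c\text{ adjacent to }v}\sqrt{q_c}\,\phi(c).$$

Orient each component of the forest towards one of its ends, so that every vertex has exactly one parent. If the point $v$ has parent $c_0$, then
$$\sqrt{q_{c_0}}\,\phi(c_0)=\Psi(v)-\sum_{c\text{ child of }v}\sqrt{q_c}\,\phi(c).$$
By Cauchy–Schwarz,
$$q_{c_0}\phi(c_0)^2\le(1-\gamma-q_{c_0})\Big(\frac{\Psi(v)^2}{\gamma}+\sum_{c\text{ child of }v}\phi(c)^2\Big).$$
Use $1-\gamma-q_{c_0}\le(1-\gamma)(1-q_{c_0})$, divide by $1-q_{c_0}$, and sum over $v$. Each cell $c$ is the parent of $(1-q_c)/q_c$ points and the child of exactly one. We obtain
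$$\|\phi\|^2\le(1-\gamma)\big(\gamma^{-1}\|\Psi\|^2+\|\phi\|^2\big),$$
which implies (9). ∎

### The first $\ell^2$-Betti number vanishes

Let $b:\Gamma\to\ell^2\Gamma$ be a crossed homomorphism. For $g$ in the first factor of $H$ and $h$ in the second,
$$(1-g)\,b(h)=(1-h)\,b(g).$$
The right side has norm at most $2\|b(g)\|$. The first factor is nonamenable, so it has spectral gap on $\ell^2\Gamma$. Hence $b$ is bounded on the second factor. After subtracting a coboundary, we may assume that $b$ vanishes there. The identity then shows that each $b(g)$ is fixed by an infinite group, so $b|_H=0$.

By (8), $b(a)\in\ker A^{(n)}$ for every $n$. The operator $A^{(n)}$ commutes with the right action of $\Gamma$, and it is onto by Lemma 7. The space $p_k\ell^2\Gamma$ has von Neumann dimension $1/m_k$. Therefore
$$\dim_\Gamma\ker A^{(n)}=1-\sum_{k\le n}2^{-k}=2^{-n}.$$
The intersection of these kernels is zero, so $b(a)=0$ and $b=0$. Thus $H^1(\Gamma,\ell^2\Gamma)=0$, and $\beta_1^{(2)}(\Gamma)=0$.

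### The circle-valued cocycle

Let $(X,\mu)$ be any Bernoulli shift of $\Gamma$, and let $V=L^2_0(X;\mathbb R)$. Choose $u_0\in V$ taking the values $\pm1/4$, each with probability $1/2$. We construct $u_n\in V$ such that
$$D_ku_n\text{ is integer valued for all }k\le n,\qquad\|u_n-u_{n-1}\|_2\le2\cdot10^{-n}.$$

Given $u_{n-1}$, the function $f=D_nu_{n-1}$ is $r_n$-invariant. Since $X$ is nonatomic and $r_n$ has finite order, there is an $r_n$-invariant set $B$ of measure $\int(f-\lfloor f\rfloor)\,d\mu$. Put
$$w=\lfloor f\rfloor+1_B-f.$$
Then $w\in p_nV$, $|w|\le1$, and $f+w$ is integer valued. By Lemma 7 there is $v\in V$ with $D_kv=0$ for $k<n$, with $D_nv=w$, and with
$$\|v\|_2\le\frac{2^{n+1}}{m_n\sqrt{L_n}}=2\cdot10^{-n}.$$
Set $u_n=u_{n-1}+v$.

The $u_n$ converge in $L^2$ to a function $u$. Every $D_ku$ is integer valued, and $\|u-u_0\|_2\le2/9$. The points $\pm1/4$ are at distance $1/2$ in $\mathbb R/\mathbb Z$, so $u_0$ is at mean distance at least $1/4$ from every constant modulo 1. Since $2/9<1/4$, the function $u$ is not constant modulo 1.

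By (8), there is a crossed homomorphism $b$ from $\Gamma$ to the module of measurable functions $X\to\mathbb R/\mathbb Z$, with $b|_H=0$ and $b(a)=u\bmod1$. Then $c(g,x)=b(g)(gx)$ is a cocycle.

Suppose $c$ were cohomologous to a homomorphism $\rho$. Then $b(g)=\rho(g)+\varphi-g\varphi$ for some measurable $\varphi:X\to\mathbb R/\mathbb Z$. Since $b|_H=0$, the function $e^{2\pi i\varphi}$ is an eigenfunction of the mixing action of $H$, so $\varphi$ is constant. But then $b(a)=\rho(a)$ is constant, a contradiction. This proves Theorem C. ∎
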